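\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage{cite}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\AT}{\operatorname{AT}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cG}{\mathcal G}

\title[Sharp Sobolev inequalities below the quadratic exponent]
{Sharp Sobolev inequalities on minimal immersions\\
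below the quadratic exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $2\leq p<n$, the Aubin--Talenti constant is known to be the best
$L^p$-Sobolev constant on $n$-dimensional Euclidean minimal immersions of
any codimension. We extend this to $p\geq2-1/(1+\sqrt n)$, and to
$p\geq11/10$ in codimensions five and six. In these ranges we show that
only totally geodesic immersions carry extremals. For all remaining
exponents, including the isoperimetric endpoint, we obtain the Euclidean
constant up to a factor $2^{1/n}$ in every codimension. The proofs use a
signed kernel on the normal contact set and an entropy estimate on a
Cheeger set.
\end{abstract}

\maketitle

\section{Introduction}

Throughout the paper $n\geq3$, $1<p<n$, $q=p/(p-1)$ and $p^*=np/(n-p)$.
Aubin~\cite{Aubin} and Talenti~\cite{Talenti} showed that the smallest
constant in the inequality
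\[
 \|f\|_{L^{p^*}(\R^n)}\leq\AT(n,p)\|\nabla f\|_{L^p(\R^n)},
 \qquad f\in C_c^\infty(\R^n),
\]
is
\begin{equation}\label{AT}
 \AT(n,p)=n^{-1/p}\left(\frac{p-1}{n-p}\right)^{1/q}c_{n,p}^{-1/n},
 \qquad c_{n,p}=\int_{\R^n}(1+|z|^q)^{-n}\dd z.
\end{equation}
As $p\downarrow1$, this number tends to $(n\omega_n^{1/n})^{-1}$, where
$\omega_n$ is the volume of the unit ball, and one recovers the
isoperimetric inequality. It is a long-standing conjecture that the
Euclidean isoperimetric inequality holds on every $n$-dimensional minimal
submanifold of $\R^{n+m}$. By rearrangement, the conjecture is equivalent
to the validity on such submanifolds of the Sobolev inequality with
constant $\AT(n,p)$ for all $1<p<n$.

Let $X:\Sigma\to\R^{n+m}$ be an isometric immersion of an $n$-manifold
without boundary. We denote by $\II$ its second fundamental form and by
$H=\tr\II$ its mean curvature vector. By a compact domain we mean a
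compact $n$-dimensional submanifold of $\Sigma$ with smooth, possibly
empty, boundary. Allard~\cite{Allard} and Michael and
Simon~\cite{MichaelSimon} proved that every compact domain satisfies
\begin{equation}\label{MS}
 |\partial\Omega|+\int_\Omega|H|\dd\vol_\Sigma\geq C\,|\Omega|^{(n-1)/n}.
\end{equation}
The constant $C=4^{-n-1}\omega_n^{1/n}$ of \cite{MichaelSimon} does not
depend on $m$, but it is far from the conjectured value $n\omega_n^{1/n}$.
Brendle~\cite{Brendle} reached that value for $m\leq2$, by extending
Cabr\'e's use of the Alexandrov--Bakelman--Pucci (ABP)
method~\cite{Cabre}. His constant in higher codimension tends to zero as
$m\to\infty$; see Sun~\cite{Sun} for a refinement. Han and Xu~\cite{HanXu}
settled the cases $m=3,4$ by exploiting the convexity of the fibres of
the contact set. Impera, Rimoldi and Veronelli~\cite{IRV} treated the
range $m\leq4$ in hyperbolic space. For two-dimensional surfaces, Li, Wu
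and Zhou~\cite{LWZ} proved the conjecture in all codimensions.

For $n\geq3$ and $m\geq5$, the sharp results known to us require
$p\geq2$. In that range Balogh, Krist\'aly and Mester~\cite{BKM} found a
Sobolev constant for minimal submanifolds which is independent of $m$ and
asymptotic to $\AT(n,p)$ as $n\to\infty$. Their constant for $p<2$ depends
on $m$. Xu and Zhu~\cite{XuZhu} then obtained $\AT(n,p)$ itself for
$2\leq p<n$, and Case and Mengesha~\cite{CaseMengesha} proved a sharp
inequality for $p=2$ with a mean curvature term, together with its
equality cases. The restriction in \cite{XuZhu} has a definite source:
the density $(1+|z|^q)^{-n}$ is a positive mixture of Gaussians only when
$p\geq2$.

We show that the sharp inequality continues past this threshold. Let
$\mathcal D^{1,p}(\Sigma)$ be the closure of $C_c^\infty(\Sigma)$ for the
norm $\|f\|_{L^{p^*}}+\|\nabla^\Sigma f\|_{L^p}$. Completeness of $\Sigma$
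is not assumed.

\begin{theorem}\label{Sob}
Let $n\geq3$, $m\geq1$, $1<p<n$, and let $X:\Sigma\to\R^{n+m}$ be a minimal
isometric immersion of an $n$-manifold without boundary. Assume one of the
following:
\begin{enumerate}
\item[\textup{(i)}] $m$ is arbitrary and $p\geq2-\dfrac1{1+\sqrt n}$;
\item[\textup{(ii)}] $m\leq6$ and $p\geq11/10$, or $m\leq8$ and $p\geq6/5$;
\item[\textup{(iii)}] $m\leq2j$ and $q\leq2j^{j/(j-1)}/(j-1)$ for some
integer $j\geq2$.
\end{enumerate}
Then
\begin{equation}\label{SobI}
 \|f\|_{L^{p^*}(\Sigma)}\leq\AT(n,p)\|\nabla^\Sigma f\|_{L^p(\Sigma)},
 \qquad f\in\mathcal D^{1,p}(\Sigma),
\end{equation}
and the constant cannot be lowered on any $\Sigma$. If $\Sigma$ is
connected and a nonzero $f\in\mathcal D^{1,p}(\Sigma)$ gives equality, then
$X(\Sigma)$ lies in an affine $n$-plane.
\end{theorem}

For example, (i) covers $p\geq1.64$ when $n=3$, and (iii) covers
$p\geq3/2$ in all dimensions when $m\leq16$. The last assertion of the
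theorem also adds to the case $p>2$, for which \cite{XuZhu} excludes only
compactly supported smooth extremals.

Our second result applies to every exponent and every codimension. It
determines the best constant in \eqref{MS} up to a factor $2^{1/n}$.

\begin{theorem}\label{Iso}
Let $n\geq3$, $m\geq1$, and let $X:\Sigma\to\R^{n+m}$ be an isometric
immersion of an $n$-manifold without boundary. Then every compact domain
satisfies \eqref{MS} with
\begin{equation}\label{Cn}
 C=C_n:=\left(2\pi e\,\frac{n-1}{n+1}\right)^{1/2}n^{\frac{n-2}{2(n-1)}},
 \qquad\text{and}\qquad C_n>2^{-1/n}\,n\omega_n^{1/n}.
\end{equation}
In particular, $|\partial\Omega|^n\geq\frac12n^n\omega_n|\Omega|^{n-1}$ if
$X$ is minimal.
\end{theorem}

Thus a compact minimal submanifold has at most twice the volume of the
Euclidean ball with the same boundary area. For surfaces this is Simon's
inequality $L^2\geq2\pi A$; see \cite{Topping}. Rearrangement gives the
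following asymptotically sharp estimate, which is independent of the
codimension also for $p<2$.

\begin{corollary}\label{All}
Let $n\geq3$ and $1<p<n$. On an $n$-dimensional Euclidean minimal immersion
without boundary, of any codimension,
\[
 \|f\|_{L^{p^*}(\Sigma)}\leq2^{1/n}\AT(n,p)\|\nabla^\Sigma f\|_{L^p(\Sigma)},
 \qquad f\in C_c^\infty(\Sigma).
\]
\end{corollary}

We do not prove the full conjecture. For $m\geq5$ and $p$ close to $1$, we
have not been able to remove the factor $2^{1/n}$.

The proof of Theorem~\ref{Sob} uses a weighted Neumann problem as in
\cite{Brendle}. From Xu and Zhu~\cite{XuZhu} we take the idea of a radial
kernel whose marginal on every $n$-plane is $(1+|z|^q)^{-n}$. For $p<2$
this kernel changes sign. From Han and Xu~\cite{HanXu} we take the exact
area formula on the contact set and the convexity of its fibres, which
they combine with the Gauss--Bonnet theorem in codimension four. Our fibre
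estimate, Lemma~\ref{Fib}, works in all codimensions and asks only that the
radial \emph{tails} of the kernel be positive. One kernel is then enough:
it gives a sharp Gagliardo--Nirenberg inequality, which we integrate to
obtain \eqref{SobI}.

For Theorem~\ref{Iso} we pass to a Cheeger set, on which boundary integrals
are controlled by interior ones, and follow the entropy of its volume
measure under Gaussian smoothing. Combining entropy with the
Cram\'er--Rao inequality goes back to Stam~\cite{Stam}. The entropy of a
heated measure is also used by De Philippis, Gennaioli, Pigati and
Rindler~\cite{DGPR} in their proof of the anisotropic Michael--Simon
inequality.

Section~\ref{Ker} contains the construction of the kernel, the fibre
estimate, and the positivity of the tails. Theorem~\ref{Sob} is proved in
Section~\ref{Proof}. Theorem~\ref{Iso} and Corollary~\ref{All} are proved
in Section~\ref{Rest}, which is independent of the two preceding sections.

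\section{Signed kernels and normal-fibre estimates}\label{Ker}

\subsection{The contact set of a minimal immersion}

Let $X:\Sigma\to\R^N$ be minimal, let $\Omega\subset\Sigma$ be a compact
domain with outer conormal $\eta$, and let $u\in C^2(\Omega)$. We identify
$T_x\Sigma$ with its image in $\R^N$. For $v\in T_x^\perp\Sigma$ put
\[
 \Phi(x,v)=\nabla^\Sigma u(x)+v,\qquad
 Q_{x,v}=D^2_\Sigma u(x)-\langle\II(x),v\rangle .
\]
For $x$ in the interior of $\Omega$, let $A_x$ be the set of
$v\in T_x^\perp\Sigma$ such that $u-\langle X,\Phi(x,v)\rangle$ attains its
minimum over $\Omega$ at $x$. The following is a variant of
\cite[Theorem~1.1]{HanXu}.

\begin{proposition}\label{Contact}
Each $A_x$ is closed and convex, and for $v\in A_x$ we have $Q_{x,v}\geq0$
and $\tr Q_{x,v}=\Delta_\Sigma u(x)$. If $\partial_\eta u\geq L>0$ on
$\partial\Omega$, then every integrable Borel function $G$ on $\R^N$
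satisfies
\begin{equation}\label{Area}
 \int_\Omega\left(\int_{A_x}G(\Phi(x,v))\det Q_{x,v}\dd v\right)_+
 \dd\vol_\Sigma(x)
 \geq\int_{\R^N}G\dd y-\int_{\{|y|\geq L\}}|G|\dd y .
\end{equation}
\end{proposition}

\begin{proof}
The set $A_x$ is defined by a family of non-strict affine inequalities in
$v$. The matrix $Q_{x,v}$ is the Hessian of a function at an interior
minimum, and its trace is $\Delta_\Sigma u$ because $H=0$.

Let $k(x)$ be the number of points $x'\in\Omega$ with $X(x')=X(x)$ and
$u(x')=u(x)$. Since $X$ is locally injective and $\Omega$ is compact, $k$
is finite and upper semicontinuous. The convex function
$\psi(y)=\max_\Omega(\langle X,y\rangle-u)$ is differentiable at almost
every $y$. At such a point all maximizers satisfy $X(x)=\nabla\psi(y)$, so
they form exactly one fibre of the map $(X,u)$. The interior maximizers are
the points $x$ for which $y=\Phi(x,v)$ with $v\in A_x$. Hence
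\[
 \chi(y)=\sum_{(x,v):\ v\in A_x,\ \Phi(x,v)=y}\frac1{k(x)}
\]
lies in $[0,1]$ almost everywhere. If $|y|<L$, then
$\partial_\eta(u-\langle X,y\rangle)>0$, so no maximizer lies on
$\partial\Omega$. Thus $\chi=1$ almost everywhere on $\{|y|<L\}$.

In the splitting into tangential and normal directions, the differential
of the $C^1$ map $\Phi$ is block triangular with diagonal blocks $Q_{x,v}$
and the identity. The area formula, applied to the positive and negative
parts of $G$, therefore gives
\[
 \int_\Omega\frac1{k(x)}\int_{A_x}G(\Phi(x,v))\det Q_{x,v}\dd v
 \dd\vol_\Sigma(x)=\int_{\R^N}\chi G\dd y .
\]
As $k\geq1$, this implies \eqref{Area}.
\end{proof}

\subsection{A signed kernel with prescribed marginals}

Fix an integer $j\geq2$ with $2j\geq m$, and regard $X$ as an immersion
into $\R^N$ with $N=n+2j$. Set
\[
 \alpha=\frac q2,\qquad \varphi(s)=(1+s^\alpha)^{-n},\qquad
 \cG(y)=(-\pi)^{-j}\varphi^{(j)}(|y|^2),\quad y\in\R^N\setminus\{0\}.
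\]
For $i\geq1$ we have
$|\varphi^{(i)}(s)|\leq Cs^{-i}\min\{s^\alpha,s^{-n\alpha}\}$. Since
$\alpha>1/2$, the kernel $\cG$ is integrable on $\R^N$ and on every affine
subspace of dimension $2j$. Polar coordinates give
\begin{equation}\label{Plane}
 \int_{\R^2}\varphi^{(i)}(s+|v|^2)\dd v=-\pi\varphi^{(i-1)}(s),\qquad s>0.
\end{equation}
Applying this $j$ times, we find for each $n$-dimensional linear subspace
$V\subset\R^N$ and each $z\in V$ that
\begin{equation}\label{Marg}
 \int_{V^\perp}\cG(z+v)\dd v=\varphi(|z|^2),\qquad
 \int_{\R^N}\cG\dd y=c_{n,p}.
\end{equation}

Our substitute for the positivity of $\cG$ involves the function
\begin{equation}\label{Tj}
 T_j(s)=\sum_{i=0}^{j-1}\frac{(-s)^i}{i!}\varphi^{(i)}(s)
 =\frac{s^j}{(j-1)!}\left(-\frac{\mathrm d}{\mathrm ds}\right)^{j-1}
 \frac{\varphi(s)}s .
\end{equation}
The second equality is Leibniz' rule. We consider the condition
\begin{equation}\label{T}
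 T_j(s)>0\qquad\text{for all }s>0.
\end{equation}

\begin{lemma}\label{Tail}
Assume \eqref{T}. For $z\in V$ with $|z|^2=s_0$, the quantity
\[
 \tau(s_0,r)=\int_{\{v\in V^\perp:\ |v|>r\}}\cG(z+v)\dd v
\]
is a positive continuous function of $(s_0,r)\in[0,\infty)^2$.
\end{lemma}

\begin{proof}
We have $T_j'(s)=(-s)^{j-1}\varphi^{(j)}(s)/(j-1)!$, $T_j(0)=1$ and
$T_j(\infty)=0$. In polar coordinates,
\[
 \tau(s_0,r)=-\int_{s_0+r^2}^\infty\Bigl(1-\frac{s_0}s\Bigr)^{j-1}T_j'(s)\dd s .
\]
Continuity follows by dominated convergence, and $\tau(0,r)=T_j(r^2)>0$.
For $s_0>0$ the weight $(1-s_0/s)^{j-1}$ is nonnegative and strictly
increasing. An integration by parts then writes $\tau$ as the sum of a
nonnegative boundary term and a positive integral.
\end{proof}

\subsection{Fibrewise comparison}

Although $\cG$ may change sign, its integral over a convex part of a fibre
never exceeds its integral over the whole fibre.

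\begin{lemma}\label{Fib}
Assume \eqref{T}. Let $V\subset\R^N$ be an $n$-dimensional linear subspace,
$z\in V$, and let $C\subset V^\perp$ be closed and convex. Then
\begin{equation}\label{FibI}
 \int_C\cG(z+v)\dd v\leq\varphi(|z|^2).
\end{equation}
For each $R>0$ there is $\delta=\delta(n,p,j,R)\in(0,1)$ such that the right
side can be replaced by $(1-\delta)\varphi(|z|^2)$ whenever $|z|\leq R$ and
$C$ lies in a slab of width $R$.
\end{lemma}

\begin{proof}
For a Borel set $S\subset V^\perp$, let $D_S(r)$ be the fraction of the
sphere $\{|v|=r\}$ which lies in $S$. If $D_S$ is nondecreasing, the
layer-cake formula for $D_S$ and Lemma~\ref{Tail} give, for every $r>0$,
\begin{equation}\label{Mono}
 \int_S\cG(z+v)\dd v=\int_{V^\perp}D_S(|v|)\cG(z+v)\dd v
 \geq D_S(r)\min_{0\leq r'\leq r}\tau(|z|^2,r')\geq0.
\end{equation}

Suppose first that $0\in C$. Then $D_S$ is nondecreasing for
$S=V^\perp\setminus C$, and \eqref{FibI} follows from \eqref{Marg} and
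\eqref{Mono}. If $C$ lies in a slab of width $R$, then $D_S(2R)$ is at least
a positive number depending only on $j$. Since $\varphi\leq1$ and $\tau$ has
a positive minimum on $[0,R^2]\times[0,2R]$, the refined bound follows too.

Suppose now that $C$ is nonempty and $0\notin C$. Let $v_0$ be the point of
$C$ nearest to the origin, so that
\[
 C\subset P=\{v\in V^\perp:\langle v-v_0,v_0\rangle\geq0\}.
\]
We claim that $D_S$ is nondecreasing for $S=P\setminus C$. It vanishes for
$r\leq|v_0|$. For $r>|v_0|$, parametrize $P\cap\{|v|=r\}$ by
$v=v_0+\ell\omega$, where $\omega$ is a unit vector with
$a=\langle v_0,\omega\rangle\geq0$ and $\ell>0$ solves
$r^2=\ell^2+2a\ell+|v_0|^2$. The cosine of the angle between $\omega$ and
$v$ is $(\ell+a)/r$. The area element of the sphere, divided by $r^{2j-1}$,
is therefore
\[
 \Bigl(\frac\ell r\Bigr)^{2j-2}\frac{\ell}{\ell+a}\dd\omega .
\]
For fixed $\omega$, the length $\ell$ increases with $r$. Both $\ell/r$ and
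$\ell/(\ell+a)$ are nondecreasing in $\ell$. So is the indicator of $S$ at
$v_0+\ell\omega$, because $C$ is convex and contains $v_0$. This proves the
claim.

By \eqref{Mono}, the integral over $C$ is at most the integral over $P$.
We integrate out $2j-2$ directions orthogonal to $v_0$ by \eqref{Plane} and
use $\varphi'\leq0$:
\[
 \int_P\cG(z+v)\dd v
 =-\frac1\pi\int_{\{y\in\R^2:\ y_1\geq|v_0|\}}\varphi'(|z|^2+|y|^2)\dd y
 \leq\frac12\varphi(|z|^2).
\]
Both assertions follow in this case.
\end{proof}

\subsection{Positivity of the tails}

Condition \eqref{T} holds for all $j$ if $\varphi(s)/s$ is completely
monotone, that is, the Laplace transform of a nonnegative measure. This is
weaker than the complete monotonicity of $\varphi$ used in \cite{XuZhu}, and
it persists for some $\alpha>1$.

\begin{lemma}\label{CM}
If $n\geq3$ and $\alpha=1+1/(2\sqrt n)$, then $F(s)=s^{-1}(1+s^\alpha)^{-n}$
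is completely monotone on $(0,\infty)$.
\end{lemma}

\begin{proof}
Put $b=1/\alpha$ and $\theta=\pi(1-b)=\pi/(2\sqrt n+1)$. The function $F$ is
meromorphic off $(-\infty,0]$. Its only poles are $\zeta=e^{i\pi b}$ and
$\bar\zeta$, both in the left half-plane, and $F(s)=O(|s|^{-2})$ at
infinity. Hence $F$ is the Laplace transform of
\begin{equation}\label{Brom}
 K(\lambda)=\frac1\pi\im\int_2^{2+i\infty}e^{\lambda s}F(s)\dd s,
 \qquad\lambda>0.
\end{equation}
The initial point may be moved along the positive real axis, and the path
may be deformed in the upper half-plane, provided that it does not cross
$\zeta$ and $\re s$ stays bounded above. We show that $K>0$.

\smallskip\noindent\emph{Step 1: choice of parameters.}
Let $\rho=5/6$ if $n=3$, and $\rho=3/(2\sqrt n)$ if $n\geq4$. Set
\[
 \kappa=n\alpha\rho-1,\qquad t_0=\frac\rho{1+\rho},\qquad
 \lambda_0=\frac\kappa{t_0^b\cos\theta},\qquad
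 I_n=\int_{-\pi/2}^{\pi/2}\cos^{n-2}\sigma\dd\sigma .
\]
We need the two inequalities
\begin{align}
 e^{-\kappa}(1+\rho)^n(\sec\theta)^{n-1}I_n&<\pi\rho,\label{NumA}\\
 \kappa\Bigl(\tan\theta+\frac{\theta(\sec\theta-1)}{\alpha\rho}\Bigr)
 &<\pi-\theta.\label{NumB}
\end{align}
For $n=3$ we have $\theta=0.7037\ldots$, $\kappa=2.2216\ldots$ and $I_3=2$.
The left sides are less than $2.31$ and $2.35$, and the right sides exceed
$2.61$ and $2.43$.

Let $n\geq4$ and $x=n^{-1/2}$. Then $\theta=\pi x/(2+x)\leq\pi/5$, and on
this interval
\begin{equation}\label{Trig}
 \tan\theta\leq\theta+\tfrac25\theta^3,\qquad
 \sec\theta\leq1+\tfrac35\theta^2 .
\end{equation}
Indeed, both Taylor series have nonnegative coefficients, so it is enough
to check $\theta=\pi/5$. From $\kappa=n\rho-1/4$ and
$\log(1+\rho)\leq\rho-3\rho^2/(6+4\rho)$ we get
\[
 -\kappa+n\log(1+\rho)\leq\frac14-\frac9{8(1+x)} .
\]
Integrating the first bound in \eqref{Trig} and using $\theta^2\leq5x^2$
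gives
\[
 (n-1)\log\sec\theta\leq\frac{n\theta^2}2(1-x^2)(1+x^2)
 \leq\frac{\pi^2}{8(1+x)} .
\]
Moreover $\sqrt n\,I_n\leq\pi$. This holds for $n=4,5$, and passes from $n$
to $n+2$ because $I_{n+2}=(1-1/n)I_n$. The left side of \eqref{NumA} is thus
at most $\pi x\exp((\pi^2-7)/8)<1.44\,\pi x<\pi\rho$.

For \eqref{NumB}, note that $\kappa\theta=3\pi/4-\theta$ and
$\theta/(\alpha\rho)=\pi b^2/3$. By \eqref{Trig}, it suffices to show that
\[
 \theta\Bigl(\frac{3\pi}4-\theta\Bigr)
 \left[\frac{2\theta}5+\frac\pi5\Bigl(1-\frac\theta\pi\Bigr)^2\right]<\frac\pi4 .
\]
When the square bracket is multiplied out, both terms have positive
logarithmic derivative on $(0,\pi/5]$. Their sum at $\pi/5$ is less than
$0.72$.

\smallskip\noindent\emph{Step 2: the case $\lambda\geq\lambda_0$.}
The variable $w=s^\alpha$ maps the sector $0\leq\arg s\leq\pi b$ onto the
closed upper half-plane and sends $\zeta$ to $-1$. In this variable,
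\[
 \pi\alpha K(\lambda)=\im\int e^{\lambda w^b}(1+w)^{-n}\frac{\mathrm dw}w .
\]
We integrate over a small half-circle about $0$, then along the negative
axis to $-t_0$, and then along the ray $w=-t_0+i\ell e^{i\theta}$,
$\ell\geq0$. As its radius tends to zero, the half-circle contributes $\pi$.
With $r=|w|^b$, the segment contributes
\[
 \alpha\int_0^{t_0^b}a(r)\sin(\lambda r\sin\theta)\dd r,\qquad
 a(r)=\frac{e^{-\lambda r\cos\theta}}{r(1-r^\alpha)^n}.
\]
The derivative of $\log a$ is increasing, and at $r=t_0^b$ it equals
$(\lambda_0-\lambda)\cos\theta\leq0$. So $a$ is positive and nonincreasing,
and this contribution is nonnegative.

On the ray, the argument of $\mathrm d(w^b)/\mathrm d\ell$ is
$\pi/2+\theta-(1-b)\arg w\in[\pi/2,\pi]$. Hence $\re w^b$ is nonincreasing
and $|e^{\lambda w^b}|\leq e^{-\kappa}$. Also $|w|\geq t_0$. The line
containing the ray has distance $d=(1-t_0)\cos\theta$ from $-1$, and the
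integral of $|1+w|^{-n}$ over this line is $d^{1-n}I_n$. The contribution of
the ray therefore has absolute value at most
\[
 e^{-\kappa}t_0^{-1}d^{1-n}I_n
 =\rho^{-1}e^{-\kappa}(1+\rho)^n(\sec\theta)^{n-1}I_n<\pi,
\]
by \eqref{NumA}. Thus $K(\lambda)>0$.

\smallskip\noindent\emph{Step 3: a barrier for $0<\lambda<\lambda_0$.}
In the $w$-plane, join $0$ to $-1$ by three pieces: the segment from $0$ to
$-t_0$; the arc $w=-1+(1-t_0)e^{i\sigma}$, $0\leq\sigma\leq\theta$; and the
segment from the end of this arc to $-1$. Under $s=w^b$ this becomes a simple
arc $\mathcal B$ from $0$ to $\zeta$. On the simply connected set
$U=\{\im s>0\}\setminus\mathcal B$ define
\[
 \Psi(s)=\lambda s-n\log(1+s^\alpha)-\log s,
\]
with the branches which are real on the positive axis. Then
$e^\Psi=e^{\lambda s}F$. We claim that the boundary values of $\im\Psi$ are
negative on both sides of $\mathcal B\setminus\{0,\zeta\}$ and on the
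negative real axis.

On the side of $\mathcal B$ which faces the positive axis,
\[
 \im\Psi=\lambda\im w^b-n\arg(1+w)-b\arg w,
\]
with arguments in $[0,\pi]$. On the first piece this is at most
$\kappa\tan\theta-\pi b$. On the circular arc, $|w|\geq t_0$ gives
\[
 \Bigl|\frac{\mathrm d}{\mathrm d\sigma}\lambda w^b\Bigr|
 \leq\frac{b\kappa}\rho\sec\theta,\qquad
 \Bigl|\frac{\mathrm d}{\mathrm d\sigma}\log w\Bigr|\leq\frac1\rho .
\]
Since $\arg(1+w)=\sigma$ and $n-b/\rho=b\kappa/\rho$, we obtain there
\[
 \im\Psi\leq\kappa\tan\theta-\pi b+\theta\,\frac{b\kappa}\rho(\sec\theta-1)<0,
\]
by \eqref{NumB}. On the last piece write $w=-1+\ell e^{i\theta}$. Then
$\arg(1+w)$ is constant and $\arg w$ decreases with $\ell$, while $\im w^b$
increases because $\theta-(1-b)\arg w\in[0,\theta]$. So $\im\Psi$ is at most
its value at the end of the circular arc.

On the other side of $\mathcal B$, the argument of $1+s^\alpha$ is larger by
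$2\pi$, and $\im\Psi$ is smaller by $2\pi n$. On the negative axis that
argument lies in $(\pi,2\pi)$ and $\im s=0$. The claim is proved.

\smallskip\noindent\emph{Step 4: steepest descent.}
Let still $\lambda<\lambda_0$, and let $s_*$ minimize $\Psi$ on $(0,\infty)$.
Since $\Psi$ is holomorphic and nonconstant near $s_*$, and is symmetric under
conjugation there, a curve $\Gamma$ leaves $s_*$ into $U$ with
\[
 \Psi(\Gamma(\ell))=\Psi(s_*)-\ell .
\]
Extend it maximally in $U$, choosing any descending branch at a critical
point. After leaving $s_*$ it cannot accumulate at a finite boundary point of
$U$. Indeed, $\Psi\geq\Psi(s_*)$ on the positive axis, $\re\Psi\to+\infty$ at
$0$ and $\zeta$, and $\im\Psi<0$ on the rest of the boundary.

As $\im\Psi-\lambda\im s$ is bounded on $U$, the curve stays in a horizontal
strip. In that strip $\re\Psi\to\pm\infty$ as $\re s\to\pm\infty$. On a
bounded parameter interval the curve therefore stays bounded and, since the
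fibres of $\Psi$ are discrete, has a limit from which it can be continued.
Thus $\Gamma$ is defined for all $\ell\geq0$, and
$\re\Gamma(\ell)\to-\infty$. We use $\Gamma$ as the path in \eqref{Brom} and
integrate by parts:
\[
 \pi K(\lambda)=e^{\Psi(s_*)}\int_0^\infty e^{-\ell}\dd\bigl(\im\Gamma(\ell)\bigr)
 =e^{\Psi(s_*)}\int_0^\infty e^{-\ell}\im\Gamma(\ell)\dd\ell>0 .\qedhere
\]
\end{proof}

\begin{proposition}\label{Pos}
Under each of the hypotheses \textup{(i)--(iii)} of Theorem~\ref{Sob},
condition \eqref{T} holds for some integer $j\geq2$ with $2j\geq m$.
\end{proposition}

\begin{proof}
Hypothesis (i) says that $\alpha\leq\alpha_n=1+1/(2\sqrt n)$. With
$a=\alpha/\alpha_n\leq1$ and $F$ as in Lemma~\ref{CM}, we have
$\varphi(s)/s=s^{a-1}F(s^a)$. Complete monotonicity is preserved by products
and by composition with the Bernstein function $s^a$; see
\cite[Chapters~1 and~3]{SSV}. Hence $\varphi(s)/s$ is the Laplace transform
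of a nonzero nonnegative measure on $(0,\infty)$, and \eqref{Tj} gives
\eqref{T} for every $j$.

For (ii) and (iii), let $T_j^0$ be defined by \eqref{Tj} with
$e^{-s^\alpha}$ in place of $\varphi$. The gamma integral for $\varphi$ gives
\[
 T_j(s)=\frac1{\Gamma(n)}\int_0^\infty
 \lambda^{n-1}e^{-\lambda}\,T_j^0(\lambda^{1/\alpha}s)\dd\lambda .
\]
As $T_j^0(0)=1$, it suffices to prove $T_j^0\geq0$. We have
$T_1^0=e^{-s^\alpha}$ and
\begin{equation}\label{Rec}
 T_{i+1}^0(s)=T_i^0(s)-\frac si\,(T_i^0)'(s).
\end{equation}
With $x=\alpha s^\alpha$, this yields
\begin{align*}
 e^{s^\alpha}T_3^0&=1+\frac{3-\alpha}2x+\frac{x^2}2,\\
 e^{s^\alpha}T_4^0&=1+\frac{\alpha^2-6\alpha+11}6x+\frac{2-\alpha}2x^2+\frac{x^3}6 .
\end{align*}
The first polynomial is nonnegative on $[0,\infty)$ if
$\alpha\leq3+2\sqrt2$, and $p\geq11/10$ means $\alpha\leq11/2$. If
$p\geq6/5$, then $\alpha\leq3$, and the second polynomial is at least
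$1+x(x-1)(x-2)/6>0$. This settles (ii).

Assume (iii). By \eqref{Rec}, for $\re z>0$,
\[
 \mathcal T(z):=\int_0^\infty T_j^0(s)s^{z-1}\dd s
 =\frac1\alpha\Gamma\Bigl(\frac z\alpha\Bigr)\prod_{i=1}^{j-1}\Bigl(1+\frac zi\Bigr).
\]
The series for the trigamma function gives
\[
 (\log\mathcal T)''(z)=\int_0^\infty te^{-zt}\nu(t)\dd t,\qquad
 \nu(t)=\frac1{1-e^{-\alpha t}}-\sum_{i=1}^{j-1}e^{-it}.
\]
Here $\nu\geq0$, since for $0<y<1$ hypothesis (iii) implies
\[
 (1-y^\alpha)\sum_{i=1}^{j-1}y^i=\frac{1-y^\alpha}{1-y}(y-y^j)
 \leq\max\{1,\alpha\}\,\frac{j-1}{j^{j/(j-1)}}\leq1 .
\]
Integrating twice, we find a real constant $c$ such that, for purely
imaginary $z$,
\[
 \log\frac{\mathcal T(1+z)}{\mathcal T(1)}
 =cz+\int_0^\infty(e^{-zt}-1+zt)\,\frac{e^{-t}\nu(t)}t\dd t .
\]
By the L\'evy--Khintchine formula, $\mathcal T(1+z)/\mathcal T(1)$ is the
characteristic function of a probability measure. It is also the Fourier
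transform of the integrable function $t\mapsto e^tT_j^0(e^t)/\mathcal T(1)$,
which must therefore be nonnegative.
\end{proof}

\begin{remark}
Since $T_2=\varphi-s\varphi'>0$, our argument also recovers the sharp
inequality of \cite{HanXu} for $m\leq4$ and all $p>1$. It cannot reach $p=1$
when $j=3$. With $x=n\alpha s^\alpha/(1+s^\alpha)$ one has
$T_3/\varphi=1+\frac{3-\alpha}2x+\frac{n+1}{2n}x^2$, which is negative at
$x=1$ if $\alpha\geq7$.
\end{remark}

\section{Proof of the sharp Sobolev inequality}\label{Proof}

In this section $X$ is minimal, $j$ is given by Proposition~\ref{Pos}, and
$\nabla=\nabla^\Sigma$. Integrals without a specified measure are taken with
respect to the induced volume or boundary area. We may assume that $\Sigma$
is connected: since $p<p^*$, the inequalities on the components can be
summed. A compact domain has nonempty boundary, because the coordinates of
$X$ are harmonic. Set
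\[
 \gamma=pq^{p-1},\qquad \varepsilon(L)=\int_{\{|y|\geq L\}}|\cG|\dd y,
\]
so that $\varepsilon(L)\to0$ as $L\to\infty$.

\subsection{The Neumann estimate}

Let $\Omega$ be a connected compact domain, and let $w$ be a positive smooth
function on $\Omega$ such that
\begin{equation}\label{L}
 L:=\frac{n\int_\Omega w^{-n-1}\bigl(1-\gamma^{-1}|\nabla w|^p\bigr)}
 {\int_{\partial\Omega}w^{-n}}>0 .
\end{equation}
This value of $L$ is the compatibility condition for the linear problem
\begin{equation}\label{Neu}
 \operatorname{div}_\Sigma(w^{-n}\nabla u)
 =nw^{-n-1}\bigl(1-\gamma^{-1}|\nabla w|^p\bigr)\ \text{ in }\Omega,
 \qquad\partial_\eta u=L\ \text{ on }\partial\Omega .
\end{equation}
The right side is $C^1$, so Schauder theory provides a solution
$u\in C^2(\Omega)$. With the contact sets of this solution, define
\[
 \mathcal F(x)=\left(\int_{A_x}\cG(\Phi(x,v))\det Q_{x,v}\dd v\right)_+ .
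\]

\begin{proposition}\label{Est}
We have $\int_\Omega\mathcal F\geq c_{n,p}-\varepsilon(L)$, and at every
interior point
\begin{equation}\label{Point}
 \mathcal F\leq(1+|\nabla u|^q)^{-n}\Bigl(\frac{\Delta_\Sigma u}n\Bigr)_+^n
 \leq w^{-n}.
\end{equation}
If $|\nabla u(x)|\leq R$, and if a unit vector $e\in T_x\Sigma$ satisfies
$\II(e,e)\ne0$ and $\Delta_\Sigma u(x)\leq R|\II(e,e)|$, then
$\mathcal F(x)\leq(1-\delta)w(x)^{-n}$, with $\delta$ from Lemma~\ref{Fib}.
\end{proposition}

\begin{proof}
The integral bound follows from \eqref{Area} and \eqref{Marg}. By
\eqref{Neu} and Young's inequality $ab\leq\gamma^{-1}a^p+b^q$,
\begin{equation}\label{Lap}
 \Delta_\Sigma u
 =\frac nw\bigl(1-\gamma^{-1}|\nabla w|^p+\langle\nabla w,\nabla u\rangle\bigr)
 \leq\frac nw(1+|\nabla u|^q).
\end{equation}
This gives the second inequality in \eqref{Point}.

On $A_x$ we have $0\leq\det Q_{x,v}\leq J:=(\Delta_\Sigma u(x)/n)_+^n$. Since
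$\det^{1/n}$ is concave on nonnegative symmetric matrices, the sets
$C_t=\{v\in A_x:\det Q_{x,v}\geq t\}$ are closed and convex. By Fubini's
theorem,
\[
 \int_{A_x}\cG(\Phi(x,v))\det Q_{x,v}\dd v
 =\int_0^J\int_{C_t}\cG(\nabla u(x)+v)\dd v\dd t .
\]
Lemma~\ref{Fib} now gives the first inequality in \eqref{Point}. Finally,
$0\leq Q_{x,v}(e,e)\leq\Delta_\Sigma u(x)$ on $A_x$, so
$\langle\II(e,e),v\rangle$ stays in an interval of length
$\Delta_\Sigma u(x)$. Under the last hypothesis, every $C_t$ therefore lies
in a slab of width $R$, and the refined part of Lemma~\ref{Fib} applies.
\end{proof}

\subsection{From Gagliardo--Nirenberg to Sobolev}

Fix a nonzero $f\in\mathcal D^{1,p}(\Sigma)$. For $t>0$, put
$w=|f|^{-p/(n-p)}+t$ on $\{f\ne0\}$, and define $\nabla w$ there by the chain
rule. Let
\[
 M(t)=\int_{\{f\ne0\}}w^{-n},\qquad
 M_1(t)=\int_{\{f\ne0\}}w^{-n-1},\qquad
 E(t)=\int_{\{f\ne0\}}w^{-n-1}|\nabla w|^p .
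\]
In each integrand, a bounded continuous function of $|f|$ multiplies
$|f|^{p^*}$ or $|\nabla f|^p$. In particular, the three integrals are finite.

\begin{proposition}\label{GN}
For every $t>0$,
\begin{equation}\label{GNI}
 E(t)\geq\gamma\,c_{n,p}^{p/n}\,M_1(t)M(t)^{-p/n}.
\end{equation}
\end{proposition}

\begin{proof}
Choose $f_k\in C_c^\infty(\Sigma)$ converging to $f$ in $\mathcal D^{1,p}$,
with $f_k\to f$ and $\nabla f_k\to\nabla f$ almost everywhere. Choose an
exhaustion of $\Sigma$ by connected compact domains $\Omega_k$ whose
interiors contain $\supp f_k$. On $\Omega_k$ set
\[
 w_k=(f_k^2+\epsilon_k^2)^{-p/(2(n-p))}+t .
\]
Let $\epsilon_k\downarrow0$ so fast that
$\epsilon_k^{p^*}|\partial\Omega_k|\to0$, and that $(f_k^2+\epsilon_k^2)^{1/2}$
and the length of its gradient, extended by zero outside $\Omega_k$, tend to
$|f|$ in $L^{p^*}$ and to $|\nabla f|$ in $L^p$. By the form of the
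integrands,
\begin{equation}\label{Conv}
\begin{gathered}
 \int_{\Omega_k}w_k^{-n}\to M,\qquad \int_{\Omega_k}w_k^{-n-1}\to M_1,\\
 \int_{\Omega_k}w_k^{-n-1}|\nabla w_k|^p\to E,\qquad
 \int_{\partial\Omega_k}w_k^{-n}\to0 .
\end{gathered}
\end{equation}

Let $\lambda>0$ satisfy $\lambda^pE<\gamma M_1$. By \eqref{Conv}, the numbers
$L_k$ which \eqref{L} assigns to $\lambda w_k$ tend to $+\infty$.
Proposition~\ref{Est} gives, for large $k$,
\[
 \lambda^{-n}\int_{\Omega_k}w_k^{-n}\geq c_{n,p}-\varepsilon(L_k).
\]
Hence $M\geq c_{n,p}\lambda^n$. This forces $E>0$, and \eqref{GNI} follows on
letting $\lambda$ increase to $\lambda_*=(\gamma M_1/E)^{1/p}$.
\end{proof}

In $\R^n$, estimate \eqref{GNI} is one of the sharp Gagliardo--Nirenberg
inequalities of Del Pino and Dolbeault~\cite{DPD}; see also \cite{CNV}. Such
inequalities are known to imply the Sobolev inequality by
truncation~\cite{BCLS}. The shifts in $t$ used here do so without loss in the
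constant.

\begin{proof}[Proof of Theorem~\ref{Sob}: the inequality]
Tonelli's theorem gives
\[
 \int_0^\infty E(t)\dd t=\frac1n\Bigl(\frac p{n-p}\Bigr)^p\|\nabla f\|_{L^p}^p .
\]
Since $M'=-nM_1$, $M(0+)=\|f\|_{L^{p^*}}^{p^*}$ and $M(\infty)=0$,
\[
 \int_0^\infty M_1M^{-p/n}\dd t=\frac{\|f\|_{L^{p^*}}^p}{n-p}.
\]
Integrating \eqref{GNI} over $t$ therefore yields
\[
 \|\nabla f\|_{L^p}^p\geq
 n\Bigl(\frac{n-p}{p-1}\Bigr)^{p-1}c_{n,p}^{p/n}\|f\|_{L^{p^*}}^p .
\]
By \eqref{AT}, this is \eqref{SobI}.
\end{proof}

\subsection{Sharpness and equality}

On any Riemannian $n$-manifold, concentrating truncated Euclidean extremals at
a point shows that the Sobolev constant is at least $\AT(n,p)$; see
\cite[Proposition~3.4]{XuZhu}, which covers all $1<p<n$. It remains to treat
the case of equality.

\begin{proof}[Proof of Theorem~\ref{Sob}: the equality case]
Suppose that $f\ne0$ gives equality in \eqref{SobI}. Then \eqref{GNI} is an
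equality for almost every $t$. Fix such a $t$, and keep the notation of the
proof of Proposition~\ref{GN}, so that $M=c_{n,p}\lambda_*^n$. By
\eqref{Conv}, we can let $\lambda_k\uparrow\lambda_*$ so slowly that the
numbers $L_k$ assigned to $W_k=\lambda_kw_k$ still tend to infinity. Let $u_k$
and $\mathcal F_k$ be the corresponding functions. Proposition~\ref{Est} shows
that $W_k^{-n}-\mathcal F_k\geq0$ and
\[
 \int_{\Omega_k}(W_k^{-n}-\mathcal F_k)\longrightarrow0 .
\]
After passing to a subsequence, at almost every $x\in\{f\ne0\}$ the sequences
$W_k(x)$ and $\nabla W_k(x)$ converge, the first to a positive number, and
\begin{equation}\label{One}
 W_k(x)^n\mathcal F_k(x)\longrightarrow1 .
\end{equation}

Fix such a point. By \eqref{Point} and the identity in \eqref{Lap},
\[
 W_k^n\mathcal F_k\leq
 \left(\frac{1+|\nabla W_k||\nabla u_k|}{1+|\nabla u_k|^q}\right)^n .
\]
As $q>1$, it follows from \eqref{One} that $\nabla u_k(x)$ is bounded. By
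\eqref{Lap}, so is $\Delta_\Sigma u_k(x)$. If $\II(x)\ne0$, the last part of
Proposition~\ref{Est} applies with $R$ independent of $k$, contradicting
\eqref{One}.

Thus $\II$ vanishes on a set of positive measure. A minimal immersion is
locally a real-analytic graph, and $\Sigma$ is connected. Hence $\II\equiv0$,
and $X(\Sigma)$ lies in an affine $n$-plane.
\end{proof}

\section{The remaining exponents}\label{Rest}

Now $X:\Sigma\to\R^N$ is any isometric immersion, and $\Omega\subset\Sigma$ is
a nonempty compact domain.

\subsection{A trace inequality on a Cheeger set}

For a set $S\subset\Omega$ of finite perimeter in $\Sigma$, with reduced
boundary $\partial^*S$, put
\[
 \mathcal P(S)=\mathcal H^{n-1}(\partial^*S)+\int_S|H|\dd\vol_\Sigma,\qquad
 h=\inf_{S\subset\Omega,\ |S|>0}\frac{\mathcal P(S)}{|S|}.
\]
We refer to \cite{Maggi} for sets of finite perimeter. By the local
isoperimetric inequality, the quotient tends to infinity as $|S|\to0$.
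Compactness and lower semicontinuity therefore give a minimizer, which we fix
and call $S$. Define
\[
 \mu=\frac{\vol_\Sigma|_S}{|S|},\qquad
 \sigma=\frac{\mathcal H^{n-1}|_{\partial^*S}}{|S|}+|H|\mu,\qquad
 \bar h=h\sqrt{\frac{n+1}{n-1}} .
\]
Then $\mu$ is a probability measure and $\sigma$ has mass $h$. For every
smooth map $B:\Sigma\to\R^N$, the divergence theorem and
$\Delta_\Sigma X=H$ give
\begin{equation}\label{Var}
 \left|\int\langle\mathrm dB,\mathrm dX\rangle\dd\mu\right|\leq\int|B|\dd\sigma .
\end{equation}
Differentials carry the Hilbert--Schmidt norm, so $|\mathrm dX|^2=n$. The
choice $B=X$ shows that $h>0$.

\begin{lemma}\label{Trace}
For a smooth map $B:\Sigma\to\R^N$, let
\[
 a=\int\langle\mathrm dB,\mathrm dX\rangle\dd\mu,\qquad
 \beta=\bar h\|B\|_{L^2(\mu)},\qquad
 D=\Bigl\|\mathrm dB-\frac an\,\mathrm dX\Bigr\|_{L^2(\mu)} .
\]
Then $a^2\leq\beta^2+2\beta D$.
\end{lemma}

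\begin{proof}
Let $\phi\geq0$ be smooth. For almost every $s$, the definition of $h$,
applied to $S\cap\{\phi<s\}$, gives
\[
 h\,\mu\{\phi<s\}\leq\sigma\{\phi<s\}
 +|S|^{-1}\mathcal H^{n-1}(S\cap\{\phi=s\}).
\]
The measures $h\mu$ and $\sigma$ have the same mass, so this is equivalent to
\[
 \sigma\{\phi\geq s\}\leq h\,\mu\{\phi\geq s\}
 +|S|^{-1}\mathcal H^{n-1}(S\cap\{\phi=s\}).
\]
Integrating over $s>0$ and using the coarea formula, we obtain
\begin{equation}\label{TraceI}
 \int\phi\dd\sigma\leq h\int\phi\dd\mu+\int|\nabla^\Sigma\phi|\dd\mu .
\end{equation}

Take $\phi=|B|^2$ and write $\beta_0=h\|B\|_{L^2(\mu)}$. Since $\mathrm dX$ has
operator norm one,
\[
 |\nabla^\Sigma\phi|\leq2|B|\Bigl(\frac{|a|}n
 +\Bigl|\mathrm dB-\frac an\,\mathrm dX\Bigr|\Bigr).
\]
Now \eqref{Var}, \eqref{TraceI} and the Cauchy--Schwarz inequality give
\[
 a^2\leq h\int|B|^2\dd\sigma\leq\beta_0^2+\frac2n\beta_0|a|+2\beta_0D .
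\]
Insert $2\beta_0|a|\leq\frac{n+1}{n-1}\beta_0^2+\frac{n-1}{n+1}a^2$ and
rearrange. The result is
\[
 a^2\leq\beta^2+2\,\frac{n\sqrt{n^2-1}}{n^2+1}\,\beta D
 \leq\beta^2+2\beta D .\qedhere
\]
\end{proof}

\subsection{Gaussian smoothing}

Let $x$ be a random point with law $\mu$, let $Z=X(x)$, and let $\xi$ be an
independent standard Gaussian vector in $\R^N$. For $t>0$ put
$Y_t=Z+\sqrt t\,\xi$. Write $\mathcal N_t$ for the density of $\sqrt t\,\xi$
and $\varrho_t$ for the density of $Y_t$. The mutual information and the
minimal mean square error are
\[
 \mathcal I(t)=\E\log\frac{\mathcal N_t(Y_t-Z)}{\varrho_t(Y_t)},\qquad
 \mathcal M(t)=\E\bigl|Z-\E[Z\mid Y_t]\bigr|^2 .
\]
We use the identity of Guo, Shamai and Verd\'u~\cite[Theorem~2]{GSV}, a form of
de Bruijn's identity. It states that, for any random vector $Z$ with finite
second moment, the derivative of $\mathcal I$ with respect to $1/t$ is
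$\mathcal M/2$. Since $\mathcal I(t)\to0$ as $t\to\infty$,
\begin{equation}\label{IM}
 \mathcal I(t)=\frac12\int_t^\infty\frac{\mathcal M(s)}{s^2}\dd s .
\end{equation}

\begin{lemma}\label{Err}
If $\ell>0$ and $t=\ell^2/((1+\ell)\bar h^2)$, then
$\mathcal M(t)\geq n^2t/(n+\ell)$.
\end{lemma}

\begin{proof}
The function $\hat z(y)=\E[Z\mid Y_t=y]$ is bounded. Its Gaussian average
$\Theta(z)=\E\,\hat z(z+\sqrt t\,\xi)$ is smooth, with
\[
 \sqrt t\,\partial_e\Theta(z)=\E\bigl[\hat z(z+\sqrt t\,\xi)\langle\xi,e\rangle\bigr].
\]
Let $B=X-\Theta\circ X$. Fix $x\in\Sigma$ and an orthonormal basis
$e_1,\ldots,e_n$ of $T_x\Sigma$. Bessel's inequality for the orthonormal
functions $1,\langle\xi,e_1\rangle,\ldots,\langle\xi,e_n\rangle$ gives the
Cram\'er--Rao bound
\[
 \E_\xi\bigl|X(x)-\hat z(X(x)+\sqrt t\,\xi)\bigr|^2
 \geq|B(x)|^2+t\,|\mathrm dX-\mathrm dB|^2(x).
\]
We integrate against $\mu$ and use the notation of Lemma~\ref{Trace}. Since
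$\mathrm dB-(a/n)\,\mathrm dX$ is orthogonal to $\mathrm dX$ in $L^2(\mu)$,
\[
 \frac{\mathcal M(t)}t\geq\frac{(n-a)^2}n+D^2+\frac{1+\ell}{\ell^2}\beta^2 .
\]
By Lemma~\ref{Trace}, $a^2\leq(1+1/\ell)\beta^2+\ell D^2$. Therefore
\[
 \frac{\mathcal M(t)}t\geq\frac{(n-a)^2}n+\frac{a^2}\ell\geq\frac{n^2}{n+\ell}.
 \qedhere
\]
\end{proof}

\begin{lemma}\label{Small}
We have
$\displaystyle\limsup_{t\downarrow0}
\Bigl(\mathcal I(t)+\frac n2\log(2\pi et)\Bigr)\leq\log|\Omega|$.
\end{lemma}

\begin{proof}
Let $U\subset\Sigma$ be a relatively compact open neighbourhood of $\Omega$.
Relative entropy is nonnegative, so the expression for $\mathcal I(t)$ does not
decrease if $\varrho_t$ is replaced by the probability density
$y\mapsto|U|^{-1}\int_U\mathcal N_t(y-X(x'))\dd\vol_\Sigma(x')$. This gives
\[
 \mathcal I(t)+\frac n2\log(2\pi t)\leq\log|U|-\E\log J_t(x,\xi),
\]
where
\[
 J_t(x,\xi)=(2\pi t)^{-n/2}\int_U
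 \exp\left(\frac{\langle X(x')-X(x),\xi\rangle}{\sqrt t}
 -\frac{|X(x')-X(x)|^2}{2t}\right)\dd\vol_\Sigma(x').
\]
Restrict the integral to a normal neighbourhood of $x$ and substitute
$x'=\exp_x(\sqrt t\,y)$. If $\xi^\top$ is the projection of $\xi$ to
$T_x\Sigma$, Fatou's lemma yields
\[
 \liminf_{t\downarrow0}J_t(x,\xi)
 \geq(2\pi)^{-n/2}\int_{T_x\Sigma}e^{\langle y,\xi\rangle-|y|^2/2}\dd y
 =e^{|\xi^\top|^2/2}.
\]
The region $|y|\leq1$ alone shows that $\log J_t\geq-C-|\xi|$ for small $t$,
uniformly in $x\in\Omega$. A second use of Fatou's lemma gives
$\liminf\E\log J_t\geq n/2$. Finally, let $|U|\downarrow|\Omega|$.
\end{proof}

\subsection{The isoperimetric and Sobolev estimates}

\begin{proof}[Proof of Theorem~\ref{Iso}]
The substitution $t=\ell^2/((1+\ell)\bar h^2)$ is an increasing bijection of
$(0,\infty)$, with $\mathrm dt/t=(2/\ell-1/(1+\ell))\dd\ell$. By \eqref{IM} and
Lemma~\ref{Err},
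\[
 \mathcal I(t)\geq\frac12\int_\ell^\infty\frac{n^2}{n+r}
 \Bigl(\frac2r-\frac1{1+r}\Bigr)\dd r
 =n\log\frac{n+\ell}\ell-\frac{n^2}{2(n-1)}\log\frac{n+\ell}{1+\ell}.
\]
Add $\frac n2\log(2\pi et)$ and let $\ell\downarrow0$. Lemma~\ref{Small} gives
\[
 \log|\Omega|\geq\frac n2\log\frac{2\pi e}{\bar h^2}+\frac{n(n-2)}{2(n-1)}\log n,
\]
which says that $h|\Omega|^{1/n}\geq C_n$. Since
$\mathcal P(\Omega)\geq h|\Omega|$, inequality \eqref{MS} holds with $C=C_n$.

It remains to show that $\vartheta_n=C_n^n/(n^n\omega_n)$ exceeds $1/2$. For
$n=3$,
\[
 \vartheta_3=\frac{(\pi e)^{3/2}\,3^{3/4}}{36\pi}=0.502\ldots
\]
For $n\geq4$, Stirling's bound $\omega_n\leq(2\pi e/n)^{n/2}/\sqrt{\pi n}$ gives
\[
 \vartheta_n\geq\sqrt\pi\,\Bigl(\frac{n-1}{n+1}\Bigr)^{n/2}n^{-\frac1{2(n-1)}} .
\]
The last two factors increase with $n$, because $n\operatorname{artanh}(1/n)$ and
$(\log n)/(n-1)$ decrease. At $n=4$ the right side is $0.506\ldots$, which
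completes the proof of \eqref{Cn}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{All}]
Let $V(s)=|\{|f|>s\}|$, and let $f^*$ be the radially decreasing function on
$\R^n$ with distribution function $V$. For almost every $s\in(0,\max|f|)$, the
set $\{|f|\geq s\}$ is a compact domain. H\"older's inequality, the coarea
formula and Theorem~\ref{Iso} give
\[
 \int_{\{|f|=s\}}|\nabla^\Sigma f|^{p-1}\dd\mathcal H^{n-1}
 \geq\frac{\mathcal H^{n-1}(\{|f|=s\})^p}{(-V'(s))^{p-1}}
 \geq2^{-p/n}\,\frac{\bigl(n\omega_n^{1/n}V(s)^{(n-1)/n}\bigr)^p}{(-V'(s))^{p-1}} .
\]
As in the proof of the P\'olya--Szeg\H o inequality in \cite{Talenti}, the
integral over $s$ of the last fraction is $\|\nabla f^*\|_{L^p(\R^n)}^p$. Hence
\[
 \|f\|_{L^{p^*}(\Sigma)}=\|f^*\|_{L^{p^*}(\R^n)}
 \leq\AT(n,p)\|\nabla f^*\|_{L^p(\R^n)}
 \leq2^{1/n}\AT(n,p)\|\nabla^\Sigma f\|_{L^p(\Sigma)} .\qedhere
\]
\end{proof}

\end{document}
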